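\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{otherthm}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}
\newcommand{\cF}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\codim}{codim}

\title[Compact center foliations of codimension four]{Partially hyperbolic diffeomorphisms with a uniformly compact center foliation of codimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a centrally transitive partially hyperbolic $C^1$-diffeomorphism with a uniformly compact invariant center foliation of codimension four. We prove that the leaf space is a finite quotient of the $4$-torus and that the quotient dynamics is affine. Up to codimension five, we prove that a finite cover eliminates the center holonomy. This answers Pugh's question on skew products for these systems.

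The leaf space is a priori only a topological orbifold, possibly a bad one. From the dynamics we build a smooth orbifold with the same real cohomology which is symplectic for both orientations, and we apply Seiberg--Witten theory to its resolutions.
\end{abstract}
\maketitle

\section{Introduction}

This article classifies partially hyperbolic systems with compact center leaves in the first case where neither strong bundle is one-dimensional. Let $M$ be a closed connected manifold. A $C^1$-diffeomorphism $f:M\to M$ is \emph{partially hyperbolic} if it preserves a dominated splitting
$$TM=E^s\oplus E^c\oplus E^u$$
into non-trivial bundles, with $E^s$ uniformly contracted and $E^u$ uniformly expanded. We assume that $E^c$ is tangent to an invariant foliation $\cF^c$ which is \emph{uniformly compact}: its leaves are compact and have finite holonomy. Then $f$ induces a homeomorphism $F$ of the leaf space $Q=M/\cF^c$, and $f$ is \emph{centrally transitive} if $F$ has a dense orbit. If all holonomy groups are trivial, $M\to Q$ is a fiber bundle and $f$ is called a \emph{skew product}.

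Pugh asked whether a partially hyperbolic diffeomorphism with compact center leaves is always finitely covered by a skew product \cite[Question 14.10]{HP18}. One also wants to know whether the quotient dynamics is algebraic. For uniformly compact foliations with $\dim E^u=1$, Bohnet \cite{Boh13} answered both questions positively. Her proof, like that of Franks and Newhouse \cite{Fra70,New70}, rests on the order of the unstable lines.

When both strong bundles have dimension two there is no order, and two obstacles appear. Holonomy may be a rotation, so it survives in orientation covers, and nothing says that the orbifold $Q$ is covered by a manifold. Moreover, center holonomy maps are in general not differentiable. So $Q$ comes without a smooth structure, which in dimension four is a serious matter.

Our main result is the following.

\begin{thm}\label{t.main}
Let $f:M\to M$ be a centrally transitive partially hyperbolic $C^1$-diffeomorphism with an invariant uniformly compact center foliation of codimension four. Then $f$ lifts to a finite cover of $M$ on which the center holonomy is trivial, the leaf space is $\T^4$, and the quotient dynamics is topologically conjugate to a hyperbolic automorphism. The space $M/\cF^c$ is the quotient of this torus by a finite group of affine maps.
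\end{thm}

By \cite{Boh13}, applied to $f$ or $f^{-1}$, only the case $\dim E^s=\dim E^u=2$ has to be treated. The proof has three main steps.
\begin{enumerate}
\item \emph{Smooth model}: we replace $Q$ by a smooth orbifold carrying symplectic forms for both orientations (Theorem~\ref{t.model}).
\item \emph{Trivial holonomy}: the Euler classes of the stable and unstable foliations of $Q$ vanish, and this produces the finite cover (Theorem~\ref{t.cover}).
\item \emph{Conjugacy}: all finite covers have bounded Betti numbers, and a count of periodic points identifies the torus (Section~\ref{s.torus}).
\end{enumerate}

A much simpler argument removes the holonomy when the stable dimension is odd.

\begin{thm}\label{t.odd}
Let $f$ be a centrally transitive partially hyperbolic $C^1$-diffeomorphism with an invariant uniformly compact center foliation. If $\dim E^u=2$, $\dim E^s$ is odd, and both bundles are oriented, then the center holonomy is trivial.
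\end{thm}

Together with \cite{Boh13}, these theorems cover all splittings of codimension at most five.

\begin{corol}
A centrally transitive partially hyperbolic $C^1$-diffeomorphism with an invariant uniformly compact center foliation of codimension at most five is finitely covered by a skew product.
\end{corol}

\begin{rem}[Why codimension four?]
Step (2) uses gauge theory and has no known substitute in higher dimensions. Central transitivity is used to make the invariant foliations minimal, and we do not remove it. We also leave Pugh's question open from codimension six on. Taking products with a circle shows that a classification in all codimensions would include that of transitive Anosov diffeomorphisms.
\end{rem}

\begin{example}
Let $\epsilon=e^{2\pi i/3}$ and $E=\C/\Z[\epsilon]$. Let $\Z/3$ act on $E\times E\times S^1$ by multiplying each coordinate by $\epsilon$. A hyperbolic matrix in $\mathrm{SL}(2,\Z)$, acting on $E\times E$, induces a partially hyperbolic diffeomorphism of the quotient manifold. All three bundles are oriented, and nine center circles have holonomy of order three. The intersection form of the leaf space has type $(1,3)$. So the delicate case of step (2), in which one of the numbers $b^\pm$ equals one, really occurs.
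\end{example}

\textbf{Related work:} codimension at most three is covered by \cite{Boh13}, and codimension two also by Gogolev \cite{Gog11}. Our starting point is the description of the quotient dynamics by Bohnet and Bonatti \cite{BB16}. Obstructions to Anosov diffeomorphisms on particular smooth $4$-manifolds are given in \cite{GRH14,GL16,Neo19,Zha22}. The closed forms below are obtained by the methods of Ruelle and Sullivan \cite{RS75,Sul76}. Leafwise smoothing in $3$-manifolds is due to Calegari \cite{Cal01}, and our averaging is a variant of the constructions of Whitney and Reifenberg, see \cite{FIK20}. Symplectic $4$-orbifolds with vanishing canonical class are studied in \cite{Che20,JP26}.

\textbf{This work is organized as follows:} Section~\ref{s.background} describes the leaf space and proves Theorem~\ref{t.odd}. Section~\ref{s.forms} constructs smooth structures and closed forms along the leaves. Sections~\ref{s.model}, \ref{s.trivial} and \ref{s.torus} contain the three main steps.

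\section{Background}\label{s.background}

\subsection{The leaf space}
By \cite{BB16}, $f$ is dynamically coherent, and a leaf of $\cF^{cs}$ is the union of the stable leaves through any one of its center leaves. The same holds for $\cF^{cu}$. Moreover, $F$ has the shadowing property, and its periodic points are dense in its chain recurrent set. So central transitivity implies:
\begin{equation}\tag{P}
\text{the periodic center leaves are dense in }M.
\end{equation}
From now on we only assume (P). It passes to iterates and to lifts to connected finite covers.

By Reeb stability, a center leaf has a neighborhood $T/G$ in $Q$, where $T$ is a transversal and $G$ is the holonomy group. Coherence gives $T=T^u\times T^s$. The group $G$, the changes of charts and the local lifts of $F$ act by product maps \cite[Section 5]{Boh13}. We call $T$ a \emph{product chart}, $T^u\times\{w\}$ an \emph{unstable plaque}, and $\{z\}\times T^s$ a \emph{stable plaque}.

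A small piece of a stable plaque is the injective projection of a piece of stable leaf of $f$. Hence its image under $F^k$, read in charts, has diameter tending uniformly to $0$. The same holds for unstable plaques and $F^{-k}$.

\begin{lemma}\label{l.minimal}
The foliations $\cF^{cs}$ and $\cF^{cu}$ are minimal.
\end{lemma}
\begin{proof}
Let $W$ be the center stable leaf of a periodic center leaf. If a periodic center leaf $L$ is uniformly close to $W$, its local unstable set meets $W$. Iterating backwards by a common period gives $L\subset\overline W$. By (P) the set $\overline W$ is open, so it equals $M$.

Now choose finitely many periodic leaves, of common period $m$, whose local unstable sets together meet every center stable leaf. For any such leaf $W'$, one of these sets meets $f^{mn}(W')$ for infinitely many $n>0$. So $\overline{W'}$ contains a periodic center leaf, and hence its center stable leaf. The case of $\cF^{cu}$ is symmetric.
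\end{proof}

\subsection{Margulis measures}
\begin{lemma}\label{l.measure}
There are holonomy invariant transverse measures $\mu^u$ for $\cF^{cs}$ and $\mu^s$ for $\cF^{cu}$ which are locally finite and positive on open sets. The map $f$ multiplies each of them by a positive constant different from $1$.
\end{lemma}
\begin{proof}
A ball of radius $R$ in a center stable leaf lies within stable distance $O(R)$ of one center leaf. An iterate of order $O(\log R)$ maps it into a set of bounded volume. So $\cF^{cs}$ has polynomial growth, and it has an invariant transverse measure by Plante's theorem \cite{Pla75}. These measures form a cone with compact convex base. The Schauder--Tychonoff theorem gives an eigenvector $\mu^u$ of $f$ in this cone, and it has full support by minimality.

Unit unstable disks have measure bounded below, and the iterates of one of them contain arbitrarily many disjoint unit disks. So the eigenvalue is not $1$. For $\mu^s$ use $f^{-1}$.
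\end{proof}

In a product chart, $\mu^u$ is a measure on $T^u$ and $\mu^s$ is a measure on $T^s$.

\subsection{Center holonomy}
The next lemma adapts an argument of \cite[Section 5]{Boh13}.

\begin{lemma}\label{l.holonomy}
Every holonomy group acts faithfully on $T^u$ and on $T^s$. If $E^u$ is two-dimensional and oriented, the holonomy groups are cyclic, and only finitely many are non-trivial.
\end{lemma}
\begin{proof}
Consider the set of leaves having a non-trivial holonomy element which is the identity in the unstable direction. By Newman's theorem, a periodic homeomorphism of a connected manifold which fixes an open set is the identity. So in a chart this set is the union of the sets $T^u\times\Fix(g^s)$ over the non-trivial elements $(\mathrm{id},g^s)\in G$. It is therefore closed and $\cF^{cu}$-saturated. As generic leaves have no holonomy, it is empty by Lemma~\ref{l.minimal}. The same argument applies to $T^s$.

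If $T^u$ is an oriented surface, $G$ acts near the origin as a cyclic group of rotations, by Ker\'ekj\'art\'o's theorem \cite{CK94}. The singular points of the chart then lie on $\{0\}\times T^s$. So the singular set of $Q$ is covered by some number $N$ of small stable plaques. Being invariant, it is covered by $N$ sets of arbitrarily small diameter, and it is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.odd}]
Suppose that $g$ is a holonomy element of prime order. By Lemma~\ref{l.holonomy}, the origin is an isolated fixed point of $g$ on $T^s$. By Smith theory \cite[Chapter V]{Bor60}, the fixed set of an orientation preserving homeomorphism of prime order has even codimension. This is impossible if $\dim T^s$ is odd.
\end{proof}

\subsection{Standing assumptions}
For the rest of the paper, $\dim E^s=\dim E^u=2$. After passing to a cover and an iterate, both bundles are oriented and $f$ preserves the orientations.

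Then $Q$ is a closed oriented topological $4$-orbifold with finitely many singular points. At each of them it has a product chart $D\times D\subset\C^2$ on which the $n$-th roots of unity act by
\begin{equation}\label{e.singular}
(z,w)\mapsto(\epsilon z,\epsilon^aw),\qquad \gcd(a,n)=1.
\end{equation}
Homology has real coefficients unless stated otherwise. The space $Q$ is a Euclidean neighborhood retract and satisfies Poincar\'e duality.

\section{Smooth structures and closed forms along the leaves}\label{s.forms}

We treat the unstable foliation of $Q$. Everything has a stable counterpart, marked by the index $s$. No compatibility between the two smooth structures will be needed.

\subsection{Leafwise smoothing}
Let $W$ be a smooth surface and $D$ an open disk. Let $h:W\times D\to\R^2$ be a continuous family of open topological embeddings of $W$. Call $h$ \emph{smooth} at a point if, near that point, the maps $h(\cdot,w)$ are local diffeomorphisms depending continuously on $w$ in the $C^\infty$ topology. We use the following classical theorem.

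\begin{otherthm}[Smoothing of surfaces with parameters]\label{t.surface}
If $h$ is smooth near a closed set $C\subset W\times D$ and $K\subset W\times D$ is compact, there is a homeomorphism $g$ of $W\times D$ such that $h\circ g$ is smooth near $K$. It preserves each $W\times\{w\}$ and has compact support disjoint from $C$.
\end{otherthm}

This is the two-dimensional case of parametrized smoothing theory \cite[Essay V]{KS77}, \cite{BL74}, combined with isotopy extension \cite{EK71}. One proceeds over products of small handles of $W$ and $D$. The obstructions lie in the homotopy groups of $\mathrm{Top}(2)/\mathrm O(2)$, which vanish.

\begin{lemma}\label{l.leafwise}
The unstable foliation has an oriented atlas whose changes of charts have the form $(z'(z,w),w'(w))$, with all $z$-derivatives of $z'$ continuous. It can be chosen to contain the charts \eqref{e.singular} near the singular points.
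\end{lemma}
\begin{proof}
Start with the singular charts and add finitely many regular charts, one at a time. Suppose that the structure is defined near a compact set $K'$, and let $K''$ be a compact subset of the next chart, with coordinates $(z,w)$. Cover $K'\cap K''$ by finitely many compact sets, each lying in a box of the existing structure contained in the new chart. Apply Theorem~\ref{t.surface} to $z$ in these boxes successively, taking for $C$ the sets already treated. The modified coordinate is smooth near $K'\cap K''$. So the two structures glue on suitable neighborhoods of $K'$ and $K''$.
\end{proof}

The new charts need not be product charts, and $F$ need not be leafwise smooth.

\subsection{An ambient orbifold}
Choose a leafwise Riemannian metric, equal to $|dz|^2$ in the singular charts. Let $P^u\to Q$ be the unit tangent bundle of the unstable foliation. Over a chart it is $(D\times D\times S^1)/G$, with coordinates $(z,w,\zeta)$, where $G$ acts freely. So $P^u$ is a topological manifold with a locally free circle action, foliated by smooth three-dimensional plaques.

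Take invariant bump functions $\chi$ in finitely many charts, whose positivity sets cover $Q$. To a regular chart and to a singular chart attach, respectively, the maps
$$(\chi,\ \chi z,\ \chi w,\ \chi\zeta)\qquad\text{and}\qquad(\chi,\ \chi z\zeta^{-1},\ \chi w\zeta^{-a},\ \chi\zeta^n),$$
extended by zero. Together they give an equivariant topological embedding $\iota^u:P^u\to V^u$ into an orthogonal representation of the circle. It is a smooth immersion on every plaque, and it varies continuously from plaque to plaque in the $C^\infty$ topology.

Let $N^u$ be a small invariant neighborhood of the image, and put $O^u=N^u/S^1$. This is a smooth orbifold containing $Q$, and we may assume that it retracts onto $Q$. The coordinates $z,w$ extend to smooth functions in its charts.

Let $e^u\in H^2(Q)$ be the Euler class of $P^u$. On the regular part of $Q$ it is the Euler class of the tangent microbundle of the foliation, which is a topological invariant. Since $H^2(Q)$ injects into the cohomology of the regular part, we have
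\begin{equation}\label{e.invariant}
F^*e^u=e^u,\qquad F^*e^s=e^s.
\end{equation}

\subsection{Foliation cycles}
An invariant transverse measure $\nu$ for the unstable foliation defines a closed current $C_\nu$ in $O^u$: one integrates over plaques, then against $\nu$. By the retraction it gives a class $[C_\nu]\in H_2(Q)$.

This class does not depend on the leafwise smooth structure. Indeed, leafwise forms resolve the sheaf $\mathcal C$ of continuous functions which are constant on plaques, and the pairing with $C_\nu$ factors through $H^2(Q;\mathcal C)$. That space is spanned by classes with compact support in a chart. The orientation identifies these with compactly supported functions of $w$, and $C_\nu$ integrates them against $\nu$. This description is purely topological. In particular $F_*[C_\nu]=[C_{F_*\nu}]$.

Let $C^s$ be the stable cycle in $O^s$ defined by $\mu^u$, and let $\xi^u\in H^2(Q)$ be its Poincar\'e dual. By Lemma~\ref{l.measure}, $\xi^u$ is multiplied under $F^*$ by a positive constant different from $1$.

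\begin{lemma}\label{l.positive}
For every non-zero $\nu$ we have $\langle\xi^u,[C_\nu]\rangle>0$.
\end{lemma}
\begin{proof}
Pull back the Thom class of the diagonal of $Q\times Q$ to $O^u\times O^s$. Represent it by a closed $4$-form $\Theta$ whose support meets $Q\times Q$ only very near the diagonal. The number to be computed is $(C_\nu\times C^s)(\Theta)$.

Take a partition of unity $(\psi_i)$ subordinate to product charts with groups $G_i$, each function being constant near the singular points. For nearby points $(z,w)$ and $(z',w')$ of the $i$-th chart, put $\widetilde\psi_i=\psi_i(z',w)$. This is a well-defined partition of unity near the diagonal, since the choice of nearby lifts is ambiguous only where the $\psi_i$ are constant.

The function $\widetilde\psi_i$ is constant on the product of the unstable plaque of height $w$ with the stable plaque of abscissa $z'$. If this constant is non-zero, the integral of $\Theta$ over the product counts the intersections of one plaque with the $G_i$-translates of the other. There are $|G_i|$ of them, all positive. As each of the two currents carries a factor $1/|G_i|$, we get
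$$(C_\nu\times C^s)(\Theta)=\sum_i\frac1{|G_i|}\int\psi_i\,d\mu^u\,d\nu.$$
This is positive because $\mu^u$ has full support.
\end{proof}

\begin{prop}\label{p.form}
There is a smooth closed $2$-form $\Omega^u$ on $O^u$ which restricts to the class $\xi^u$ and is positive on every tangent plane of the unstable foliation.
\end{prop}
\begin{proof}
We follow Sullivan \cite{Sul76}. Let $\Omega_0$ represent the pull-back of $\xi^u$ by the retraction, and let $\tau$ be the field of unit bivectors tangent to the foliation. Suppose that no function $(\Omega_0+d\eta)(\tau)$ is positive on $Q$. By the Hahn--Banach theorem there is a probability measure $m$ on $Q$ with
$$\int\Omega_0(\tau)\,dm\le0,\qquad\int d\eta(\tau)\,dm=0\quad\text{for all }\eta.$$
In a chart write $z=x+iy$ and $\tau=\varrho\,\partial_x\wedge\partial_y$. Test against the forms $g(z,w)\,dx$ and $g(z,w)\,dy$, averaged over $G$. This shows that $\varrho m$ is invariant under translations in $z$. So the current $\alpha\mapsto\int\alpha(\tau)\,dm$ equals $C_\nu$ for a non-zero transverse measure $\nu$. This contradicts Lemma~\ref{l.positive}.
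\end{proof}

\section{A smooth model of the leaf space}\label{s.model}

\begin{thm}[Smooth model]\label{t.model}
Under the standing assumptions there is a closed connected smooth $4$-orbifold $X$ with isolated cyclic singularities, and a map $\Psi:Q\to X$ inducing an isomorphism in real cohomology. If $Q$ is a manifold, so is $X$. There are a splitting $TX=L_1\oplus L_2$ into complex line bundles and closed $2$-forms $\omega_1,\omega_2$ such that:
\begin{enumerate}
\item $\omega_1+\omega_2$ tames the complex structure of $L_1\oplus L_2$, and $\omega_1-\omega_2$ tames that of $L_1\oplus\overline{L_2}$;
\item $\Psi^*c_1(L_1)=e^u$ and $\Psi^*c_1(L_2)=e^s$;
\item $\Psi^*[\omega_1]$ and $\Psi^*[\omega_2]$ are positive multiples of $\xi^u$ and $\xi^s$.
\end{enumerate}
\end{thm}

\subsection{Intuition for the proof}
Consider the map $(F^k,F^{-k}):Q\to O^u\times O^s$. For large $k$ its first component almost forgets the stable coordinate, and its second almost forgets the unstable one. So each local sheet of the image is very close to the product of a smooth unstable plaque and a smooth stable plaque. Averaging these products gives $X$. We work with the circle bundles, so that singular points need no separate construction.

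Below, $o(1)$ denotes a quantity which tends to $0$ as $k\to\infty$, uniformly in all points.

\subsection{Boxes}
Let $P_k\to Q$ be the fiber product of $(F^k)^*P^u$ and $(F^{-k})^*P^s$. It is a closed connected oriented topological $6$-manifold with a locally free action of $\T^2$. It has natural maps $\pi^u,\pi^s$ to $P^u,P^s$, and hence an equivariant map
$$\Phi=(\iota^u\pi^u,\iota^s\pi^s):P_k\to V=V^u\times V^s.$$

Fix a small $\rho>0$, independent of $k$. For $p\in P_k$ let $S_p\subset V$ be the product of the images of the plaques of radius $\rho$ around $\pi^u(p)$ and $\pi^s(p)$. These are nearly flat smooth $6$-disks, with uniform bounds on all derivatives.

\begin{lemma}\label{l.box}
There are open embeddings $\beta_p:S_p\to P_k$ with $\beta_p(\Phi(p))=p$ and
$$|\Phi(\beta_p(v))-v|=o(1).$$
\end{lemma}
\begin{proof}
Let $x\in Q$ be the point below $p$. The two plaques lie over $F^k(D^u)$ and $F^{-k}(D^s)$, where $D^u$ and $D^s$ are small pieces of the plaques through $x$. Form $D^u\times D^s$ in a product chart at $x$, and trivialize $P^u$ and $P^s$ in charts at $F^k(x)$ and $F^{-k}(x)$.

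Let $\beta_p$ send the point with coordinates $((F^kz,\zeta),(F^{-k}w,\zeta'))$ to the point over $(z,w)$ with fiber coordinates $\zeta,\zeta'$. This is injective, since $G$ acts freely on each circle and the fiber coordinates vary little. The sets $F^k(\{z\}\times D^s)$ and $F^{-k}(D^u\times\{w\})$ have diameter $o(1)$. The estimate follows from the uniform continuity of $\iota^u$ and $\iota^s$.
\end{proof}

Put $B_p=\beta_p(S_p)$. Fix $r>0$, much smaller than $\rho$ and than the radii of curvature of the $S_p$. For large $k$ the boxes have the following \emph{overlap property}.
\begin{quote}
If $q\in B_p$ and $|\Phi(q)-\Phi(p)|<20r$, then $B_p$ and $B_q$ contain the same points with image within $20r$ of $\Phi(q)$.
\end{quote}
Indeed, by Lemma~\ref{l.box} such a point of either box is joined to $q$ by a path whose image has diameter less than $50r$. Such a path cannot leave the other box.

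In this situation $\pi^u(q)$ and $\pi^s(q)$ are $o(1)$-close to the plaques of $\pi^u(p)$ and $\pi^s(p)$. So $S_q$ is $o(1)$-close to $S_p$ near $\Phi(p)$, in every $C^j$ norm.

\subsection{Averaging}
Let $m$ be the $\T^2$-invariant measure on $P_k$ which is locally the product of $(F^k)^*\mu^u$, $(F^{-k})^*\mu^s$ and Haar measure. In the coordinates $\beta_p$ it is the product of $\mu^u$, $\mu^s$ and Haar measure on the two plaques. Hence the balls of radius between $r$ and $20r$ about the center of a box have mass bounded above and below, independently of $p$ and $k$.

Let $R^0_q$ be the nearest point projection onto $S_q$. Choose a smooth function $\theta$ which is positive on $[0,16)$ and vanishes on $[16,\infty)$. For $|v-\Phi(p)|<2r$ set
$$R_p(v)=\frac{\int_{B_p}\theta\big(|v-\Phi(q)|^2/r^2\big)\,R^0_q(v)\,dm(q)}{\int_{B_p}\theta\big(|v-\Phi(q)|^2/r^2\big)\,dm(q)}.$$
The normalized weights have uniformly bounded derivatives. Thus $R_p-R_p^0=o(1)$ in every $C^j$ norm.

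The kernel of $DR^0_p(v)$ is the normal space of $S_p$ at $R_p^0(v)$, and the other eigenvalues are close to $1$. Let $\Pi_p(v)$ be the spectral projection of $DR_p(v)$ for the eigenvalues of modulus less than $1/2$. Define
$$\widehat X_p=\big\{v:\ |v-\Phi(p)|<r,\quad\Pi_p(v)\big(v-R_p(v)\big)=0\big\}.$$
With $R^0_p$ in place of $R_p$, this section of the image bundle of $\Pi_p$ is $v-R^0_p(v)$. It vanishes exactly on $S_p$, and transversally. So for large $k$, the set $\widehat X_p$ is a smooth $6$-manifold, a graph over $S_p$ of size $o(1)$ in $C^2$.

By the overlap property, $R_p=R_q$ on their common domain whenever $q\in B_p$. Glue the $\widehat X_p$ by the rule
$$(p,v)\sim(q,v)\quad\text{if }q\in B_p.$$
The overlap property shows that this is an equivalence relation. Two charts are either not glued at all or glued along their whole intersection in $V$, so the quotient $\widehat X$ is Hausdorff. It is a smooth oriented manifold immersed in $V$. The whole construction is equivariant, so $\T^2$ acts smoothly on $\widehat X$.

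Let $\widehat\Psi(p)\in\widehat X$ be the class of the point of $\widehat X_p$ nearest to $\Phi(p)$. This map is continuous and equivariant. The preimage of a class $[p,v]$ lies in $B_p$, and near $v$ the map $\widehat\Psi\circ\beta_p$ is $o(1)$-close to the parametrization of the graph. So $\widehat\Psi$ has degree one over every point. In particular it is onto, and $\widehat X$ is compact and connected.

Put $X=\widehat X/\T^2$, and let $\Psi:Q\to X$ be the induced map.

\begin{lemma}
For large $k$, the orbifold $X$ has isolated cyclic singularities, and it has none if $Q$ is a manifold.
\end{lemma}
\begin{proof}
The image of $\widehat X$ lies in $N^u\times N^s$. There the stabilizers have bounded order, and they are trivial if $Q$ is a manifold.

Let $t=(t_1,t_2)\ne1$ fix $[p,v]$, where we may assume $|v-\Phi(p)|=o(1)$. Then $tv=v$ and $tp\in B_p$. By Lemma~\ref{l.box}, the box coordinates of $tp$ and $p$ differ by $o(1)$.

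Suppose that $t_2=1$, so that $\pi^s(tp)=\pi^s(p)$. Within a box, $\pi^s$ determines all coordinates except the first fiber coordinate. Hence $tp=(t',1)p$ with $t'=1+o(1)$. The stabilizer of $p$ acts faithfully on the second circle, so $t_1=t'$. As $t_1$ has bounded order, $t_1=1$, a contradiction.

By symmetry both $t_1$ and $t_2$ are non-trivial. So stabilizers embed in a circle and are cyclic. Moreover $\pi^u(p)$ is $o(1)$-close to a singular orbit fixed by $t_1$, at which $t_1$ rotates the unstable plane non-trivially. The same holds for $t_2$ and the stable plane. Since $\widehat X_p$ is $C^1$-close to $S_p$, the action of $t$ on the normal space of the orbit has no eigenvalue $1$. So the singular point is isolated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.model}]
We have an immersion $(p_1,p_2):X\to O^u\times O^s$. Its tangent spaces are $o(1)$-close to sums of an unstable plane and a stable plane. Extend the two oriented plane fields continuously to neighborhoods of $Q$, regard them as complex line bundles, and pull them back to bundles $L_1,L_2$ on $X$. Orthogonal projection identifies $TX$ with $L_1\oplus L_2$.

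Put $\omega_1=p_1^*\Omega^u$ and $\omega_2=p_2^*\Omega^s$. By Proposition~\ref{p.form}, the taming inequalities in (1) hold on the exact sums of planes, with constants independent of $k$. So they hold on $X$ for large $k$.

The maps $p_1\Psi$ and $p_2\Psi$ are close to $F^k$ and $F^{-k}$, hence homotopic to them. With \eqref{e.invariant} this gives (2), and it gives (3) because $\xi^u,\xi^s$ are eigenvectors. Since $O^u$ retracts onto $Q$, it also shows that $\Psi^*$ is surjective. Finally, generic $\T^2$-orbits are free, so $\Psi$ has degree one. By Poincar\'e duality $\Psi^*$ is injective.
\end{proof}

\section{Trivial holonomy on a finite cover}\label{s.trivial}

\subsection{Symplectic four-manifolds}
We need the following results.

\begin{otherthm}[Taubes \cite{Tau95,Tau96}; Bauer \cite{Bau08}, Li \cite{Li06}]\label{t.gauge}
Let $(Y,\omega)$ be a closed connected symplectic $4$-manifold.
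\begin{enumerate}
\item If $b^+(Y)>1$, then $c_1(Y)\cdot[\omega]\le0$, with equality only if $c_1(Y)=0$.
\item If $c_1(Y)$ is torsion, then $b^+(Y)\le3$.
\end{enumerate}
\end{otherthm}

If $c_1(Y)$ is torsion, the identity $c_1^2=2\chi+3\sigma$ gives
\begin{equation}\label{e.signature}
\sigma=-4(1-b_1+b^+).
\end{equation}
So $b^-\le19$. If $c_1=0$ and $b_1=0$, Rochlin's theorem forces $b^+=3$, $b^-=19$ and $\chi=24$.

A symplectic $4$-orbifold $(X,\omega)$ with isolated singularities has a minimal symplectic resolution $(Y,\omega_Y)$ \cite{MW95,Che17}. Its exceptional spheres $E_j$ are symplectic and span a negative definite subspace, with orthogonal complement $H^2(X)$. The class $[\omega_Y]$ projects to $[\omega]$, and
\begin{equation}\label{e.resolution}
c_1(Y)=c_1(X)+\sum a_jE_j,\qquad a_j\ge0.
\end{equation}
Over a cyclic point of order $n$, all $a_j$ vanish exactly when the singularity has type $A_{n-1}$. Its resolution is then a chain of $n-1$ spheres, with discriminant group $\Z/n$.

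\subsection{Vanishing of the Euler classes}
Let $X$ be given by Theorem~\ref{t.model}, and put $e_i=c_1(L_i)$. The map $F^*$ preserves the intersection form and fixes $e^u,e^s$. It multiplies $\xi^u,\xi^s$ by positive constants different from $1$. Therefore
\begin{equation}\label{e.orthogonal}
e_i\cdot[\omega_j]=0,\qquad[\omega_j]^2=0\qquad(i,j=1,2).
\end{equation}
Since $\omega_1+\omega_2$ is symplectic, $[\omega_1]$ and $[\omega_2]$ span a plane $H$ of type $(1,1)$. The classes $e_i$ lie in $H^\perp$.

\begin{prop}\label{p.euler}
We have $e_1=e_2=0$, and hence $e^u=e^s=0$.
\end{prop}
\begin{proof}
We only use item (1) of Theorem~\ref{t.model} and \eqref{e.orthogonal}. These pass to connected finite orbifold covers of $X$. They also persist when $(\omega_2,L_2)$ is replaced by $(-\omega_2,\overline{L_2})$, which reverses the orientation.

Suppose that $b^+(X)>1$, and let $Y$ be the resolution for $\omega_1+\omega_2$. By \eqref{e.resolution} and \eqref{e.orthogonal},
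$$c_1(Y)\cdot[\omega_Y]=\sum a_j\,\omega_Y(E_j)\ge0.$$
By Theorem~\ref{t.gauge}, all $a_j$ vanish and $c_1(Y)=0$. Hence $e_1+e_2=0$. In the same way, $b^-(X)>1$ implies $e_1-e_2=0$. This proves the proposition if both numbers exceed $1$. If both equal $1$, then $H^\perp=0$ and we are also done.

By symmetry it remains to exclude the case
$$b^+(X)>1,\qquad b^-(X)=1,\qquad e_1=-e_2\ne0.$$
Here $H^\perp$ is positive definite, so the orbifold Euler characteristic satisfies
$$\chi_{\mathrm{orb}}(X)=e_1\cdot e_2=-e_1^2<0.$$
If the singular points have orders $n_i$, then
$$b^-(Y)=1+\sum(n_i-1),\qquad\chi_{\mathrm{orb}}(X)=\chi(Y)-\sum\Big(n_i-\frac1{n_i}\Big).$$
As $b^+(Y)\le3$, $b^-(Y)\le19$ and $2\chi(Y)=-3\sigma(Y)$, the number $\chi_{\mathrm{orb}}(X)$ has a universal lower bound.

Every connected finite cover has $b^+>1$ and $e_1\neq0$, so it falls into the same case. Since $\chi_{\mathrm{orb}}$ is negative and multiplicative, the degrees of these covers are bounded. We may therefore assume that $X$ has no non-trivial connected finite cover.

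Then the regular part $X_0$ satisfies $H_1(X_0;\Z)=0$, and so $H_1(Y;\Z)=0$. Thus $H_2(Y;\Z)$ is free of rank $22$, and
\begin{equation}\label{e.count}
\sum(n_i-1)=18,\qquad\chi_{\mathrm{orb}}(X)=6-\sum\Big(1-\frac1{n_i}\Big).
\end{equation}

We conclude by a lattice argument familiar from K3 surfaces \cite{Nik79}. Let $\Lambda$ be the lattice spanned by the $E_j$. The exact sequence
$$H_2(Y;\Z)\to H_2(Y,X_0;\Z)=\Lambda^*\to H_1(X_0;\Z)=0$$
shows that $\Lambda$ is primitive. It also shows that $\Lambda^*/\Lambda=\bigoplus\Z/n_i$ is a quotient of $H_2(Y;\Z)/\Lambda\cong\Z^4$. So at most four of the $n_i$ are even, and at most four equal $3$.

The difference $(1-1/n)-(n-1)/5$ is at most $3/10$ for even $n$. It equals $4/15$ for $n=3$, and it is non-positive for $n\ge5$. Hence
$$\sum\Big(1-\frac1{n_i}\Big)\le\frac{18}5+4\cdot\frac3{10}+4\cdot\frac4{15}=\frac{88}{15}<6.$$
By \eqref{e.count}, $\chi_{\mathrm{orb}}(X)>0$, a contradiction.
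\end{proof}

\subsection{The finite cover}
\begin{thm}\label{t.cover}
The center holonomy is trivial on some finite cover of $M$.
\end{thm}
\begin{proof}
Since $e^u=0$, the Gysin sequence gives a class in $H^1(P^u)$ which is non-zero on the circle orbits. So there is a map $\phi:P^u\to S^1$ such that $t\mapsto\phi(tp)$ has degree $d\ne0$. Write
$$\phi(tp)=t^d\phi(p)\,e^{i\alpha(t,p)},$$
with $\alpha$ continuous and $\alpha(1,p)=0$. After multiplying $\phi(p)$ by $\exp\big(i\int\alpha(t,p)\,dt\big)$, we have $\phi(tp)=t^d\phi(p)$.

Over a chart $T/G$, the set $\phi^{-1}(1)$ is the quotient of a $|d|$-sheeted cover of $T$ by a free action of $G$. So it is a manifold and a finite orbifold cover of $Q$. Its pull-back to $M$ is the required cover.
\end{proof}

\section{The quotient dynamics is a hyperbolic torus automorphism}\label{s.torus}

By Theorem~\ref{t.cover} we may assume that $Q$ is a manifold. Then $F$ is expansive and has the shadowing property. Every finite cover of $Q$ is the leaf space of a finite cover of $M$, to which an iterate of $f$ lifts. So the previous sections apply to all of these covers.

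\subsection{Betti numbers and periodic points}
The model $X$ is now a symplectic manifold, and $e_1=e_2=0$. Its first Chern class is torsion and $\chi=\sigma=0$. By Theorem~\ref{t.gauge} and \eqref{e.signature}, the manifold $Q$ and all its connected finite covers satisfy
$$2\le b_1\le4,\qquad b_2=2b_1-2.$$
Pass to a cover for which $b=b_1$ is maximal. Then every further connected finite cover induces an isomorphism in real cohomology. Pass also to an iterate with a fixed point, used as base point. Let $\Gamma=\pi_1(Q)$, and let $A$ be the action of $F$ on $H_1(Q;\Z)/\mathrm{torsion}=\Z^b$.

Near a fixed point, $F^n$ is the product of a planar contraction and an orientation preserving planar expansion. So the index is $+1$, and the number of fixed points of $F^n$ is its Lefschetz number $\ell_n$.

\begin{lemma}\label{l.count}
Let $\Delta$ be the quotient of $\Gamma$ by an $F_*$-invariant normal subgroup of finite index. Every lift of $F^n$ to the corresponding cover has exactly $\ell_n$ fixed points. In particular, $F^n_*$ fixes at most $\ell_n$ elements of $\Delta$.
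\end{lemma}
\begin{proof}
The covering map identifies the actions of the lift and of $F^n$ on real cohomology, and all indices are $+1$. For the last claim, consider the lift fixing a point over the base point. It acts on that fiber as $F^n_*$ acts on $\Delta$.
\end{proof}

Taking $\Delta=(\Z/j)^b$ with $j$ large, we see that no eigenvalue of $A$ is a root of unity.

\subsection{The abelian cover}
Let $\widetilde Q\to Q$ be the cover with group $\Z^b$.

\begin{lemma}\label{l.duality}
The homology of $\widetilde Q$ is finite-dimensional, the deck group acts unipotently on it, and $H_i(\widetilde Q)\cong H_{4-b-i}(\widetilde Q)^*$.
\end{lemma}
\begin{proof}
The groups $H_i(\widetilde Q;\C)$ are finitely generated modules over $\mathcal R=\C[\Z^b]$. The union $\Sigma\subset(\C^*)^b$ of their supports is the set of characters for which the twisted homology of $Q$ is non-zero. It is algebraic and invariant under the automorphism dual to $A$. It contains no torsion point except $1$, because finite covers have the same Betti numbers as $Q$.

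If an automorphism of $(\C^*)^b$ has no root of unity as eigenvalue, each of its invariant subvarieties is a finite union of torsion translates of subtori \cite{PR04}. Hence $\Sigma=\{1\}$, which gives the first two claims.

The third is the duality of Milnor and Barge \cite{Bar80}. For a finite-dimensional module $N$, the group $\mathrm{Ext}^p_{\mathcal R}(N,\mathcal R)$ vanishes for $p\ne b$, and it is dual to $N$ for $p=b$. Apply the universal coefficient spectral sequence to $H^{4-i}(Q;\mathcal R)\cong H_i(\widetilde Q;\C)$.
\end{proof}

\begin{lemma}
We have $b=4$ and $\ell_n=\det(I-A^n)$, and the matrix $A$ is hyperbolic.
\end{lemma}
\begin{proof}
Suppose that $b<4$. We claim that the kernel $K$ of the cup product $\bigwedge^2H^1(Q)\to H^2(Q)$ is a line.

If $b=2$, then $H^2(Q)$ is spanned by $\xi^u$ and $\xi^s$, whose eigenvalues are not $\pm1$. On the line $\bigwedge^2H^1(Q)$ the eigenvalue is $\pm1$. So $K$ is this line.

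If $b=3$, Lemma~\ref{l.duality} shows that $H^1(\widetilde Q)$ is a line with trivial deck action. The exact sequence
$$0\to H^1(\Z^b)\xrightarrow{\ \cong\ }H^1(Q)\to H^1(\widetilde Q)^{\Z^b}\to H^2(\Z^b)\to H^2(Q)$$
identifies this line with $K$.

Let $(\Gamma_i)$ be the lower central series of $\Gamma$. The rank of $\Gamma_2/\Gamma_3$ equals $\dim K=1$ \cite{Sul75}. So the torsion-free quotient of $\Gamma/\Gamma_3$ has an infinite cyclic commutator subgroup, which $F_*^2$ fixes pointwise. A finitely generated nilpotent group is residually finite. Hence this subgroup has arbitrarily large images in characteristic finite quotients, contradicting Lemma~\ref{l.count}.

Thus $b=4$. By Lemma~\ref{l.duality}, $\widetilde Q$ is acyclic over $\R$. So $H^*(Q)=H^*(\T^4)$ and $\ell_n=\det(I-A^n)\ge0$.

Suppose that $A$ has an eigenvalue of modulus one. It is not a root of unity. By Kronecker's theorem, the spectrum of $A^2$ then has the form $\{e^{\pm i\vartheta},\lambda^{\pm1}\}$ with $\lambda>1$. This gives $\det(I-A^2)<0$, a contradiction.
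\end{proof}

\subsection{The conjugacy}
Since $A$ is hyperbolic, Franks' shadowing construction \cite{Fra70} gives a continuous map $h:Q\to\T^4$ with $h\circ F=A\circ h$, inducing the projection $\Gamma\to\Z^4$.

\begin{lemma}\label{l.conjugacy}
The map $h$ is a homeomorphism.
\end{lemma}
\begin{proof}
The fixed points of $A^n$ correspond to the elements of $\Delta=\Z^4/(I-A^n)\Z^4$, a group of order $\ell_n$. By Lemma~\ref{l.count}, each lift of $F^n$ to the $\Delta$-cover has a fixed point. These lifts are indexed by $\Delta$, and a fixed point of a lift is sent to the corresponding fixed point of $A^n$. So $h:\Fix(F^n)\to\Fix(A^n)$ is onto. Both sets have $\ell_n$ elements, so it is bijective.

Consider the compact $F\times F$-invariant set
$$Z=\{(x,y)\in Q\times Q:\ h(x)=h(y)\}.$$
As $A$ is expansive, an orbit which closely shadows a pseudo-orbit of $Z$ lies in $Z$. Hence periodic points are dense in the chain recurrent set of $Z$. We have just seen that they lie on the diagonal, so the whole chain recurrent set does.

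Every orbit of $Z$ therefore has its $\alpha$- and $\omega$-limit sets in the diagonal. The diagonal is chain transitive, since $Q$ is connected and (P) holds. So every point of $Z$ is chain recurrent in $Z$, and $Z$ is the diagonal. Thus $h$ is injective, and it is a homeomorphism by invariance of domain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Return to the original $f$ and $M$. By Theorem~\ref{t.cover} and Lemma~\ref{l.conjugacy}, some iterate of $f$ lifts to a finite cover on which it is a skew product over a hyperbolic automorphism of $\T^4$. Choose a further cover $\widehat M$ corresponding to a characteristic subgroup of finite index in $\pi_1(M)$. Its center holonomy is trivial, its leaf space is a $4$-torus, and $f$ itself lifts to it.

Let $\widehat F$ be the induced homeomorphism of this torus. The deck group is finite and normalized by the lift, so some power $\widehat F^n$ is a hyperbolic affine map which commutes with the deck group. A homeomorphism of a torus commuting with a hyperbolic affine map is affine \cite{Wal68}. Hence $\widehat F$ and the deck group act affinely, and $M/\cF^c$ is the quotient of the torus by this group. Finally, $\widehat F$ is hyperbolic, so it has a fixed point and is conjugate to its linear part.
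\end{proof}

\end{document}
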